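\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SSS}{{\sf S}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\pp}{{\sf p}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bla}{{\boldsymbol\lambda}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
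\newcommand{\vt}{\vartheta}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Brauer characters of infinite symmetric groups]{{\bf Brauer characters of infinite symmetric and alternating groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Thoma's theorem in every positive characteristic: the extreme Brauer characters of the infinite symmetric and alternating groups and of their double covers are determined explicitly. Thoma's two sequences of parameters are replaced by infinitely many sequences, one for each number in $\Z[1/p]\cap[0,1-1/p)$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\SSS_\infty=\bigcup_n\SSS_n$ and $\AAA_\infty=\bigcup_n\AAA_n$ for the finitary symmetric and alternating groups, and $\hat\SSS_\infty$, $\hat\AAA_\infty$ for the unions of the Schur double covers. In this paper we determine the extreme Brauer characters of these four groups. This describes all possible limits of normalized Brauer characters of $\SSS_n$ as $n\to\infty$, although the irreducible Brauer characters of $\SSS_n$ themselves are unknown.

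Let $\FF$ be an algebraically closed field of characteristic $p>0$, and let $G=\bigcup_nG_n$ be one of the groups above. A {\em Brauer character} of $G$ is a function $\chi$ on the $p$-regular elements of $G$ such that $\chi(1)=1$ and the restriction of $\chi$ to each $G_n$ is a non-negative real combination of irreducible Brauer characters. These functions form a compact convex set $\B(G)$, whose extreme points will be called {\em extreme} Brauer characters. For $G=\SSS_\infty$ they form the minimal boundary of the modular branching graph, in which the edge multiplicities are the composition multiplicities of restrictions of irreducible modules. If $p$ is odd, a Brauer character of a double cover is {\em spin} if it takes the value $-1$ on the central involution.

In characteristic zero, Thoma \cite{Thoma} proved that the extreme characters of $\SSS_\infty$ are multiplicative over disjoint cycles, with the value
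$\sum_j\al_j^k+(-1)^{k-1}\sum_j\be_j^k$ on a cycle of length $k>1$. Here $\al_j,\be_j\geq0$ and $\sum\al_j+\sum\be_j\leq1$.

In characteristic $p$ we need the following sets of labels:
$$
\hat I:=\Z[1/p]\cap[0,1),\qquad I:=\Z[1/p]\cap[0,1-1/p).
$$
Each $x\in\hat I$ has a finite expansion $x=\sum_{i\geq1}x^{(i)}p^{-i}$ with digits $0\leq x^{(i)}<p$. For a positive integer $k$ prime to $p$, put
$$
d_k(x):=\prod_{i\geq1}\frac{\sin\big((x^{(i)}+1)k\pi/p^i\big)}{\sin(k\pi/p^i)}.
$$
Note that $d_1(x)\geq1$ for $x\in I$. Let $\Omega$ be the set of all finite or countable multisets $\om=\{(\al_j,x_j)\}$ of elements of $\R_{>0}\times I$ with $\sum_j\al_jd_1(x_j)\leq1$. If $g\in\SSS_\infty$ is $p$-regular, with non-trivial cycles of lengths $k_1,\dots,k_r$, put
$$
\chi_\om(g):=\prod_{s=1}^r\Big(\sum_j\al_j^{k_s}d_{k_s}(x_j)\Big).
$$
Finally, let $\eta$ be the normalized basic spin character of $\hat\SSS_\infty$, see \S\ref{SSSpin}.

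\vspace{2mm}
\noindent
{\bf Main Theorem.}
{\em Let $p$ be any prime.
\begin{enumerate}
\item[{\rm (i)}] The map $\om\mapsto\chi_\om$ is a bijection from $\Omega$ onto the set of extreme Brauer characters of $\SSS_\infty$.
\item[{\rm (ii)}] The extreme Brauer characters of $\AAA_\infty$ are the restrictions of the $\chi_\om$.
\item[{\rm (iii)}] Let $p$ be odd. The extreme spin Brauer characters of $\hat\SSS_\infty$, and also of $\hat\AAA_\infty$, are listed without repetition by the functions $\eta\chi_\om$, where $\om\in\Omega$ has all $x_j<(p-1)/(2p)$.
\end{enumerate}}
\vspace{2mm}

The labels $x=0$ and $x=(p-2)/p$ give $d_k(x)=1$ and $d_k(x)=(-1)^{k-1}$, so they account for Thoma's characters. For $p=2$ the label $x=1/4$ gives the reduction of the basic spin character. The consequence for finite symmetric groups is stated in Corollary~\ref{CFinite}.

Our approach loosely resembles the one used by Kleshchev and Tiep \cite{KT} to find the smallest projective representations of $\SSS_n$. They control an unknown irreducible module by restricting it to smaller natural subgroups, splitting the restriction into blocks, counting those composition factors which can be identified, and applying induction. We treat an unknown Brauer character of $\SSS_\infty$ in a similar way, but we do the counting in blocks of defect zero and in RoCK blocks, and so we do not need the branching results of \cite{KT}.

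Here is the plan. In \S2 an extreme Brauer character is encoded by a power series $F$, and in \S3 we construct the characters $\chi_\om$. The multiplicities in blocks of defect zero produce polynomials with non-negative coefficients and without zeros in a certain sector; the coefficients increase with the core (\S4). The multiplicities in blocks of weight one bound this growth. In the limit we obtain an entire function which agrees with $F$ up to a power series in $z^p$. Its zeros are certain $p$th roots of the zeros of new entire functions $Y_k$, and the multiplicities in RoCK blocks of arbitrary weight show that the $Y_k$ again satisfy our hypothesis on $F$ (\S5). Induction on the number of zeros on a circle then produces the labels $x$, one digit at a time (\S6).

Thoma's theorem is equivalent to the classification of totally positive sequences in \cite{ASW,Edrei}. Its interpretation by limits of irreducible characters is due to Vershik and Kerov \cite{VK}, and its projective version to Nazarov \cite{Naz}. We know of no earlier classification in any positive characteristic. The closest results concern inductive systems, which record the composition factors that occur but not their frequencies. Baranov and Kleshchev \cite{BK} found the minimal inductive systems for $p>2$, and Coulembier \cite{CInd,CPrime} related inductive systems and prime ideals of $\FF\SSS_\infty$ to tensor categories. The examples in \S3 are suggested by the higher Verlinde categories of Benson, Etingof and Ostrik \cite{BEO} and Coulembier \cite{CEnv}: the numbers $d_1(x)$, $x\in I$, are the Frobenius-Perron dimensions of their simple objects. The main content of our theorem is that there are no further examples. The elementary moves in \S4 are familiar from total positivity in loop groups \cite{LP}, and the one-row case of Proposition~\ref{PSector} is close to the generalized Hurwitz criterion of \cite{HKK}.

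{\em We use the notation $\ze:=e^{\pi\ii/p}$ and $t:=z^p$ everywhere.} The coefficient of $z^r$ in a series $F$ is $[z^r]F$, and $F\ll G$ means that $G-F$ has non-negative coefficients. Limits of formal series are taken coefficientwise.

\section{Preliminaries}

\subsection{Symmetric functions}
Let $\La$ be the algebra of symmetric functions over $\R$, with the usual elements $h_r,e_r,s_\la$ and the power sums $\pp_k$, see \cite{Mac}. Let $\Delta(\la)$ and $L(\la)$ be the Weyl module and the irreducible module of highest weight $\la$ for $GL_m(\FF)$, $m\geq|\la|$, and let $\ell_\la\in\La$ be the formal character of $L(\la)$. The basis dual to $\{\ell_\mu\}$ consists of the functions
$$
y_\mu:=\sum_\la[\Delta(\la):L(\mu)]\,s_\la.
$$
Only partitions $\la\unrhd\mu$ with the same $p$-core as $\mu$ occur in this sum. So $y_{(r)}=h_r$, and $y_\ka=s_\ka$ if $\ka$ is a $p$-core.

Under the characteristic map, the $y_\mu$ for $p$-restricted partitions $\mu$ of $n$ are the characters of the projective indecomposable $\FF\SSS_n$-modules, see \cite[Chapter 6]{Green}. Their non-negative combinations, for all $n$ together, will be called {\em projective}. Projective elements span the algebra $\La':=\R[\pp_k\mid p\nmid k]$, and they are closed under multiplication.

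\subsection{Positive series}
For $F\in1+z\R[[z]]$ let $\vp_F:\La\to\R$ be the algebra homomorphism with $\vp_F(h_r)=[z^r]F$. We call $F$ {\em positive} if $\vp_F(y_\mu)\geq0$ for all $p$-restricted $\mu$, and {\em strongly positive} if this holds for all partitions $\mu$. A strongly positive series has non-negative coefficients. Both properties are preserved by limits and by the substitutions $z\mapsto\al z$, $\al>0$.

\begin{Lemma}\label{LPos}
We have:
\begin{enumerate}
\item[{\rm (i)}] a product of (strongly) positive series is (strongly) positive;
\item[{\rm (ii)}] $e^{\ga z}$ is strongly positive for $\ga\geq0$;
\item[{\rm (iii)}] if $F$ is positive and $\ga>0$, then $\vp_{Fe^{\ga z}}(s_\ka)>0$ for all $p$-cores $\ka$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The Cauchy identity reads $\prod_iF(z_i)=\sum_\mu\vp_F(y_\mu)\ell_\mu(z_1,z_2,\dots)$. Products of the $\ell_\mu$, in particular the powers of $\pp_1$, are non-negative combinations of the $\ell_\mu$. This gives (ii) and the strong form of (i).

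Next, $\vp_{FG}$ is the coproduct of $\La$ followed by $\vp_F\otimes\vp_G$. The coproduct corresponds to restriction to the subgroups $\SSS_a\times\SSS_b$, and a projective module restricts to a sum of outer tensor products of projective modules. This gives the rest of (i). It also shows that $\vp_{Fe^{\ga z}}(s_\ka)\geq\vp_{e^{\ga z}}(s_\ka)>0$.
\end{proof}

\subsection{Multiplicative Brauer characters}\label{SSMult}
A real class function $\chi$ on the $p$-regular elements of $\SSS_n$ defines a linear form $\vp$ on the degree $n$ part of $\La'$, taking $\pp_{k_1}\pp_{k_2}\cdots$ to the value of $\chi$ on the cycle type $(k_1,k_2,\dots)$. By the orthogonality relations, the numbers $\vp(y_\mu)$, for $p$-restricted $\mu$, are the coefficients of the irreducible Brauer characters in $\chi$. Thus $\B(\SSS_\infty)$ is identified with the set of linear forms $\vp$ on $\La'$ which are non-negative on projective elements and satisfy $\vp(1)=1$ and $\vp(\pp_1f)=\vp(f)$.

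The next lemma is a case of the ring theorem of Vershik and Kerov.

\begin{Lemma}\label{LRing} {\rm \cite{VKRing}}
A Brauer character $\chi$ of $\SSS_\infty$ is extreme if and only if $\chi(gg')=\chi(g)\chi(g')$ whenever $g$ and $g'$ have disjoint supports.
\end{Lemma}
\begin{proof}
Let $\vp$ be extreme and let $y=y_\mu$ be projective of degree $n$. Then $\pp_1^n-y$ is projective. So the two summands of $\vp(f)=\vp(yf)+\vp((\pp_1^n-y)f)$ are non-negative multiples of elements of $\B(\SSS_\infty)$, and hence $\vp(yf)=\vp(y)\vp(f)$.

Conversely, by Choquet's theorem $\chi$ is the barycenter of a probability measure on the extreme points. If $g'$ is a conjugate of $g$ disjoint from $g$, then $\chi(gg')-\chi(g)^2$ is the variance of evaluation at $g$. So the measure is a point mass when $\chi$ is multiplicative.
\end{proof}

For a real sequence $\bc=(c_k)_{p\nmid k}$ put
$$
F_\bc(z):=\exp\sum_{p\nmid k}(-1)^{k-1}c_k\frac{z^k}{k},\qquad
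Q_\bc(z):=\frac{F_\bc(\ze z)}{F_\bc(\ze^{-1}z)}.
$$
As $\ze^k\neq\ze^{-k}$ for $p\nmid k$, the series $Q_\bc$ determines $\bc$. Call $\bc$ {\em positive} if $F_\bc$ is positive. Tensoring with the sign module preserves projectivity. So $\bc$ is positive if and only if, for every $n$, the function with value $c_{k_1}c_{k_2}\cdots$ on the cycle type $(k_1,k_2,\dots)$ is a non-negative combination of irreducible Brauer characters of $\SSS_n$. In particular, termwise products of positive sequences are positive. Sums of positive sequences are positive by Lemma~\ref{LPos}. By Lemma~\ref{LRing}, the extreme Brauer characters of $\SSS_\infty$ correspond to the positive sequences with $c_1=1$.

\subsection{Combinatorics}
A {\em bead set} of {\em charge} $c$ is a set of integers $N=\{b_0<b_1<\cdots\}$ with $b_i=c+i$ for large $i$. It represents the partition $\la(N)$ with parts $c+i-b_i$, $i\geq0$. Thus $-N$ is a set of beta-numbers for $\la(N)$, up to a shift. The partition $\la(N)$ is a $p$-core if and only if $N+p\subset N$. In this case we call $N$ a {\em core}, and the $p$ elements of $N\setminus(N+p)$ its {\em generators}. Removing a generator from a core leaves a core.

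For $n=(n_0,\dots,n_{p-1})\in\Z^p$, let $C(n)$ be the core with generators
$$
a_j:=j+pn_j\qquad(0\leq j<p).
$$
The {\em width} of $n$ is $\wid(n):=\min_j(n_{j+1}-n_j)$. We write $\eps_0,\dots,\eps_{p-1}$ for the standard basis of $\Z^p$, so that $C(n+\eps_j)=C(n)\setminus\{a_j\}$. For a tuple of partitions $\bla=(\la^{(0)},\dots,\la^{(p-1)})$, the bead set with core $C(n)$ and quotient $\bla$ is
$$
C(n;\bla):=\{a_j+p(r-1-\la^{(j)}_r)\mid0\leq j<p,\ r\geq1\}.
$$
Define a linear map $\Theta_n:\La^{\otimes p}\to\La$ by
$s_{\la^{(0)}}\otimes\dots\otimes s_{\la^{(p-1)}}\mapsto s_{\la(C(n;\bla))}$.

\subsection{RoCK blocks}
Number the factors of $\La^{\otimes p}$ from $0$ to $p-1$. Define algebra homomorphisms $\de_k:\La\to\La^{\otimes p}$ by $\de_0(f)=f\otimes1\otimes\dots\otimes1$ and
$$
\de_k(s_\nu)=\sum_{\al,\be}c^\nu_{\al\be}\;1\otimes\dots\otimes s_{\al'}\otimes s_\be\otimes\dots\otimes1\qquad(1\leq k<p).
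$$
Here $c^\nu_{\al\be}$ are the Littlewood-Richardson coefficients, $\al'$ is the conjugate of $\al$, and $s_{\al'},s_\be$ stand in the factors $k-1,k$.

If $\wid(n)$ is large compared to $d$, the block of weight $d$ with core $\la(C(n))$ is a RoCK block. Turner showed that its decomposition matrix is the product of the matrix of Leclerc-Miyachi \cite{LM} and Chuang-Tan \cite{CT} with the decomposition matrix of a sum of $(p-1)$-fold tensor products of Schur algebras; see also \cite{EK,KM}. We need only the columns labelled by quotients with a single non-empty component.

\begin{Theorem}\label{TRock} {\rm \cite[Theorem 132]{Turner}}
Let $\mu$ be any partition and $1\leq k<p$. If $\wid(n)$ is large enough, then $\Theta_n\de_k(y_\mu)$ is the character of a projective indecomposable module of a symmetric group.
\end{Theorem}

As a check on conventions, take $p=2$ and the core $(1)$. For $\mu=(2)$ and $\mu=(1^2)$ the formula gives the projective characters $s_{32}+s_{311}+s_{221}$ and $s_5+s_{32}+2s_{311}+s_{221}+s_{1^5}$ of $\SSS_5$.

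\begin{Lemma}\label{LRock0}
Let $\mu$ be any partition and $\ka=\la(C(n))$. If $\wid(n)$ is large enough, then $\Theta_n\de_0(y_\mu)=y_{\ka+p\mu}$.
\end{Lemma}
\begin{proof}
Let $d=|\mu|$, and let $\la=\la(C(n;\bla))$ have weight $d$. As the width is large, the $d$ smallest elements of $C(n;\bla)$ are congruent to $a_0$ modulo $p$. So $\la_r=\ka_r+p\la^{(0)}_r$ for $r\leq d$, and $\ka_r-\ka_{r+1}=p-1$ for $r<d$. If $\la\unrhd\ka+p\mu$, this forces $|\la^{(0)}|=d$, that is $\la=\ka+p\nu$ with $\nu=\la^{(0)}$.

It remains to show that $[\Delta(\ka+p\nu):L(\ka+p\mu)]=[\Delta(\nu):L(\mu)]$. The two highest weights on the left agree beyond row $d$, so the multiplicity can be computed in $GL_d$, see \cite[II.5.21]{Jan}. There $(\ka_1,\dots,\ka_d)$ is the Steinberg weight, up to a power of the determinant. The claim now follows from Weyl's character formula and Steinberg's tensor product theorem \cite[II.3.17--3.19]{Jan}.
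\end{proof}

\section{The characters $\chi_\om$}

\subsection{Construction}

\begin{Lemma}\label{LAtom}
For $x\in\hat I$ the sequence $(d_k(x))_{p\nmid k}$ is positive.
\end{Lemma}
\begin{proof}
Write $[m]_q=q^{m-1}+q^{m-3}+\dots+q^{1-m}$ and $q_i=e^{\pi\ii/p^i}$. As termwise products preserve positivity, it suffices to treat the sequences $([m]_{q_i^k})_{p\nmid k}$ with $1\leq m\leq p$ and $i\geq1$.

Let $T_a(q)$ be the formal character of the indecomposable tilting module of $SL_2(\FF)$ with highest weight $a$. By \cite[\S2]{Donkin}, $T_a(q)=[a+1]_q$ for $a<p$, and
$$
T_{p-1+pb}(q)=[p]_qT_b(q^p),\qquad T_{p-1+r+pb}(q)=[p]_q(q^r+q^{-r})T_b(q^p)
$$
for $0<r<p$ and $b\geq0$. Since $[p]_{q_1}=0$, induction on $i$ gives $T_a(q_i)\geq0$ for all $a$.

Let $V$ be the tilting module with character $[m]_q$, and let $P$ be a projective indecomposable $\FF\SSS_n$-module with character $y$. Then $\Hom_{\SSS_n}(P,V^{\otimes n})$ is a direct summand of $V^{\otimes n}$, so it is tilting. The weight spaces of $V^{\otimes n}$ are permutation modules, so the formal character of this summand is $y(q^{m-1},q^{m-3},\dots,q^{1-m})$. Its value at $q=q_i$ is non-negative, as required.
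\end{proof}

\begin{Proposition}\label{PExist}
For every $\om\in\Omega$, the function $\chi_\om$ is an extreme Brauer character of $\SSS_\infty$.
\end{Proposition}
\begin{proof}
A Brauer character is bounded by its degree, so $|d_k(x)|\leq d_1(x)^k$ by Lemma~\ref{LAtom}. Hence the series defining $\chi_\om$ converge absolutely. Put $\ga=1-\sum_j\al_jd_1(x_j)$. By Lemmas~\ref{LPos} and~\ref{LAtom}, the sequence
\begin{equation}\label{ESeq}
c_k=\ga\de_{k,1}+\sum_j\al_j^kd_k(x_j)\qquad(p\nmid k)
\end{equation}
is positive, and $c_1=1$.
\end{proof}

\subsection{Labels}
For $x\in\hat I$ let $S(x)$ be the multiset of the numbers
$$
\exp\Big(\pi\ii\sum_{i\geq1}r_ip^{-i}\Big),\qquad r_i\in\{x^{(i)},x^{(i)}-2,\dots,-x^{(i)}\}.
$$
It is stable under complex conjugation, its largest argument is $\pi x$, and its $k$th power sum is $d_k(x)$ for $p\nmid k$. For a multiset $Z$ in $\C\setminus\R_{\leq0}$ and $1\leq m\leq p$, put
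$$
\si_m(Z):=\{\be^{1/p}\ze^{2s-m-1}\mid\be\in Z,\ 1\leq s\leq m\},
$$
where $\be^{1/p}$ is the principal root. Thus $\si_m(\{\be\})$ consists of those $m$ of the $p$th roots of $(-1)^{m-1}\be$ which are nearest to the positive real axis. We have
\begin{equation}\label{EDigit}
\si_m(\al^pS(x))=\al S\big((m-1+x)/p\big)\qquad(\al>0,\ x\in\hat I).
\end{equation}

For $\al>0$ and $x\in I$ put
$$
B_{\al,x}(z):=\prod_{\be\in\al S(x)}\frac{1+\be\ze z}{1+\be\ze^{-1}z}.
$$
The Taylor series of $B_{\al,x}$ is $Q_\bc$ for $c_k=\al^kd_k(x)$. By a {\em Blaschke factor} we mean a function $(1-z/w)/(1-z/\bar w)$ with $\im w>0$.

\begin{Lemma}\label{LBlaschke}
Let $\{(\al_j,x_j)\}$ be a multiset in $\R_{>0}\times I$ in which only finitely many $\al_j$ exceed any given positive number. Put $B_j=B_{\al_j,x_j}$.
\begin{enumerate}
\item[{\rm (i)}] Each $B_j$ is a finite product of Blaschke factors.
\item[{\rm (ii)}] The multiset of the zeros $w$ of all the $B_j$ determines $\{(\al_j,x_j)\}$, and
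$\sum_w|\im(1/w)|=\sin(\pi/p)\sum_j\al_jd_1(x_j)$.
\item[{\rm (iii)}] If this sum is finite, $\ga\in\R$, and $\bc$ is given by {\rm (\ref{ESeq})}, then $Q_\bc$ is the Taylor series of the meromorphic function $e^{2\ii\ga\sin(\pi/p)z}\prod_jB_j(z)$.
\end{enumerate}
In particular, the characters $\chi_\om$ for $\om\in\Omega$ are pairwise distinct.
\end{Lemma}
\begin{proof}
Write $x\in I$ as $(m-1+x')/p$ with $1\leq m<p$ and $x'\in\hat I$. By (\ref{EDigit}) the product telescopes:
$$
B_{\al,x}(z)=\prod_{\be\in S(x')}\frac{1+\al\be^{1/p}\ze^{m}z}{1+\al\be^{1/p}\ze^{-m}z}.
$$
The zeros have modulus $1/\al$ and arguments $\pi-(m\pi+\arg\be)/p\in(0,\pi)$, and the poles are their conjugates. This proves (i).

The smallest of these arguments is $\pi(1-1/p-x)$. So a zero of smallest argument on a given circle $|z|=r$ identifies one of the pairs $(\al_j,x_j)$. Remove the zeros of that $B_j$ and repeat, to recover all the pairs. The formula in (ii) comes from computing $B_j'(0)$ in two ways. If the sum is finite, the product of the Blaschke factors converges locally uniformly away from the poles. Taking logarithms near $0$ gives (iii).
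\end{proof}

\section{Results involving blocks of defect zero}\label{SZero}

In this section $F=\sum f_rz^r\in1+z\R[[z]]$ is fixed. For a bead set $N=\{b_0<b_1<\cdots\}$ of charge $c$ we put
$$
\tau(N):=\vp_F(s_{\la(N)})=\det(f_{c+j-b_i})_{0\leq i,j<L}\qquad(L\text{ large}).
$$
{\em We assume that $\tau(N)>0$ for every core $N$.}

\subsection{Series supported on a core}
Let $N$ be a core of charge $c$. For $r\geq0$, let $U(N,r)$ be the space of real series $u=\sum_{b\in N}u_bz^b$ such that $Fu$ has no terms of degree $\geq c+r$. For large $L$, the coefficients of $z^c,\dots,z^{c+L-1}$ in $Fu$ are obtained from $u_{b_0},\dots,u_{b_{L-1}}$ by the matrix above, which is invertible. So $U(N,r)$ has dimension $r$, with a basis given by the first $r$ rows of the inverse matrices. Jacobi's theorem on the minors of an inverse matrix gives:

\begin{Lemma}\label{LJacobi}
Fix a basis of $U(N,r)$. For $i_1<\dots<i_r$, the determinant of its coefficients at $b_{i_1},\dots,b_{i_r}$ equals
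$$
(-1)^{i_1+\dots+i_r}\,\tau(N\setminus\{b_{i_1},\dots,b_{i_r}\})
$$
times a non-zero constant independent of $i_1,\dots,i_r$.
\end{Lemma}

Let $u_N\in U(N,1)$ be the element for which the Laurent polynomial $v_N:=Fu_N$ has top term $z^c$. By Cramer's rule,
\begin{equation}\label{ECramer}
[z^{b_i}]u_N=(-1)^i\,\tau(N\setminus\{b_i\})/\tau(N).
\end{equation}
If $b_i$ is a generator of $N$, this coefficient is non-zero and has sign $(-1)^i$.

An {\em affine permutation} is a bijection $m:\Z\to\Z$ with $m(c+p)=m(c)+p$ and $\sum_{c=1}^p(m(c)-c)=0$. For each $c$ it gives a core $N_c:=\{m(i)\mid i\geq c\}$ of charge $c$, with generators $m(c),\dots,m(c+p-1)$. Every core of charge $c$, with any ordering of its generators, arises in this way. We abbreviate $u_c:=u_{N_c}$ and $v_c:=v_{N_c}$. Then $v_{c+p}=tv_c$, and $u_c,\dots,u_{c+k-1}$ is a basis of $U(N_c,k)$. For the identity permutation, $v_c=z^c$.

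If $m(c)<m(c+1)$, the {\em move at $c$} interchanges the values of $m$ at $c+rp$ and $c+1+rp$ for all $r\in\Z$. Every affine permutation can be reached from the identity by a sequence of moves, as one sees from a reduced word.

\begin{Lemma}\label{LMove}
The move at $c$ replaces $v_{c+1}$ by $v_{c+1}+\theta v_c$ for some $\theta>0$. It does not change $v_i$ for $i\not\equiv c+1\pmod p$.
\end{Lemma}
\begin{proof}
Only the cores $N_i$ with $i\equiv c+1$ change, and $N_{c+1}$ becomes $N_c\setminus\{b\}$, where $b=m(c+1)$. The element $b$ is a generator of both $N_c$ and $N_{c+1}=N_c\setminus\{m(c)\}$, and $m(c)<b$. So by (\ref{ECramer}), the coefficients of $z^b$ in $u_c$ and $u_{c+1}$ are non-zero and have opposite signs. Choose $\theta>0$ so that $z^b$ does not occur in $u_{c+1}+\theta u_c$. This series then has the properties which characterize $u_{N_c\setminus\{b\}}$.
\end{proof}

\subsection{Wronskians}
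For Laurent series $g_1,\dots,g_k$ put
$$
W(g_1,\dots,g_k):=(2\ii)^{-k(k-1)/2}\det\big(g_r(\ze^{2s-k-1}z)\big)_{1\leq r,s\leq k},
$$
with $W=1$ for $k=0$. This expression is alternating, and multiplying one of its arguments by a series $g(t)$ multiplies it by $g((-1)^{k-1}t)$. By Vandermonde's formula,
\begin{equation}\label{EVand}
W(z^{c_1},\dots,z^{c_k})=z^{c_1+\dots+c_k}\prod_{r<s}\sin\frac{\pi(c_s-c_r)}{p}.
\end{equation}
Call a set $A=\{c_1<\dots<c_k\}$ {\em admissible} if $c_k<c_1+p$. Given an affine permutation, write $W_A:=W(v_{c_1},\dots,v_{c_k})$. Its top term is (\ref{EVand}). Let
$$
\Sigma:=\{z\neq0\mid|\arg z|\leq\pi/p\},\qquad\Sigma^+:=\{z\neq0\mid0\leq\arg z\leq\pi/p\}.
$$

\begin{Proposition}\label{PSector}
For every affine permutation and every admissible $A$, the Laurent polynomial $W_A$ has non-negative coefficients and has no zeros in $\Sigma$. If $|A|=p$, it is a monomial.
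\end{Proposition}
\begin{proof}
For the identity permutation use (\ref{EVand}). Assume the statement for $m$, and apply the move at $c$. By Lemma~\ref{LMove}, $W_A$ does not change unless $A$ meets the residue class of $c+1$ and misses that of $c$. In that case we may assume that $c+1\in A$, and $W_A$ becomes $W_A+\theta W_{A'}$, where $A'=(A\setminus\{c+1\})\cup\{c\}$. The sets $A'$, $A\cup A'$ and $A\cap A'$ are admissible. So the coefficients remain non-negative.

It remains to show that $R:=W_A/W_{A'}$ takes no negative real values on $\Sigma$. By conjugation it is enough to consider $\Sigma^+$. Apply the Desnanot-Jacobi identity to the matrix defining $W_{A\cup A'}$, using the rows of $v_c,v_{c+1}$ and the first and last columns. We get
$$
W_A(\ze z)W_{A'}(\ze^{-1}z)-W_A(\ze^{-1}z)W_{A'}(\ze z)=2\ii\,W_{A\cup A'}(z)W_{A\cap A'}(z).
$$
For $z>0$ this shows that $\im R(\ze z)>0$.

The rational function $R$ has no zeros or poles in $\Sigma^+$ and is positive on $\R_{>0}$. So $\arg R$ has a bounded continuous branch on $\Sigma^+$ which is harmonic inside and vanishes on $\R_{>0}$. On the ray $\ze\R_{>0}$ this branch takes values in $(0,\pi)+2\pi\Z$. It tends to $\pi/p$ at infinity, because $R(z)/z$ has a positive limit. Hence its values on the ray lie in $(0,\pi)$. By the maximum principle, $0\leq\arg R<\pi$ on $\Sigma^+$.
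\end{proof}

\subsection{Monotonicity}
To {\em normalize} a non-zero Laurent series is to divide it by its term of lowest degree. Let $N$ be a core of charge $c$ and $0\leq k\leq p$. We denote by $P_k[N]$ the normalization of $W(Fu^{(1)},\dots,Fu^{(k)})$, where $u^{(1)},\dots,u^{(k)}$ is any basis of $U(N,k)$. This is the normalization of $W_{\{c,\dots,c+k-1\}}$ for any affine permutation with $N_c=N$. By Proposition~\ref{PSector}, $P_k[N]$ is a polynomial with non-negative coefficients and without zeros in $\Sigma$, and $P_0[N]=P_p[N]=1$.

\begin{Lemma}\label{LMono}
Let $N$ be a core with generators $a_0<\dots<a_{p-1}$, and let $0<k<p$. Then
$$
P_k[N]\ll P_k[N\setminus\{a_i\}]\quad(i\geq k),\qquad
P_k[N]\ll P_k[N\cup\{a_i-p\}]\quad(i<k).
$$
\end{Lemma}
\begin{proof}
Let $c$ be the charge of $N$ and $J=\{c,\dots,c+p-1\}$. Consider an ordering $(m(r))_{r\in J}$ of the generators. Let $A\subset J$ be the set of positions of $a_0,\dots,a_{k-1}$, and let $P(m)$ be the normalization of $W_A$.

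For $r\in J$ write $u_r=\sum_{s\in J}\Gamma_{rs}(t)z^{m(s)}$ with $\Gamma_{rs}\in\R[[t]]$. The matrix $\Gamma(0)$ is upper triangular, and its diagonal entries are non-zero by (\ref{ECramer}). Let $A'$ be any $k$-subset of $J$, and expand $W_{A'}$ multilinearly using (\ref{EVand}). We see that $W_{A'}$ has no terms of degree less than $a_0+\dots+a_{k-1}$, and that its coefficient in this degree is a non-zero multiple of the minor of $\Gamma(0)$ with rows $A'$ and columns $A$. This minor is non-zero if $A'=A$. It is zero if $A'$ is obtained from $A$ by replacing some $r$ by $r+1$.

Now apply a move at $r$, where $r,r+1\in J$. If $A$ contains both or neither of $r,r+1$, then $A$ and $W_A$ do not change. Otherwise $r\in A$ and $r+1\notin A$. The new set of positions is then $A'=(A\setminus\{r\})\cup\{r+1\}$, and the new Wronskian is $W_{A'}+\theta W_A$. Its lowest term is that of $\theta W_A$. So a move never decreases a coefficient of $P(m)$.

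Every ordering is reached from the increasing one by such moves, and so $P_k[N]\ll P(m)$ for all $m$. For $i\geq k$, take an ordering which starts with $a_i,a_0,\dots,a_{k-1}$. Then $A=\{c+1,\dots,c+k\}$ and $N_{c+1}=N\setminus\{a_i\}$, which gives the first inequality. For $i<k$, take an ordering which starts with the $a_j$, $j<k$, $j\neq i$, and ends with $a_i$. Then $W_A=tW_{\{c-1,\dots,c+k-2\}}$ and $N_{c-1}=N\cup\{a_i-p\}$, which gives the second.
\end{proof}

\section{Results involving RoCK blocks}

In addition to the assumption of \S\ref{SZero}, {\em we now assume that $F$ is positive}. All vectors $n\in\Z^p$ below are taken of large enough width. We abbreviate
$$
\tau(n):=\tau(C(n)),\qquad P_k(n):=P_k[C(n-\eps_0-\dots-\eps_{k-1})].
$$
These do not change when $(1,\dots,1)$ is added to $n$. By Lemma~\ref{LMono},
\begin{equation}\label{EMono}
P_k(n)\ll P_k(n+\eps_i)\quad(i\geq k),\qquad P_k(n)\ll P_k(n-\eps_i)\quad(i<k).
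\end{equation}
A single difference $n_l-n_{l-1}$ can be increased by adding $\eps_{p-1},\dots,\eps_l$ if $l\geq k$, and by subtracting $\eps_0,\dots,\eps_{l-1}$ if $l<k$. Therefore
\begin{equation}\label{EMono2}
P_k(n)\ll P_k(n')\quad\text{if $n_l-n_{l-1}\leq n'_l-n'_{l-1}$ for all $l$.}
\end{equation}

\subsection{\boldmath The matrix $\Psi(n)$}
Let $a_j=j+pn_j$. Denote by $w_j(n)$ the multiple of $u_{C(n-\eps_j)}$ in which $z^{a_j-p}$ has coefficient $1$, and write
$$
w_j(n)=\sum_{i=0}^{p-1}\Psi_{ji}(n)\,z^{a_i-p},\qquad\Psi_{ji}(n)\in\R[[t]].
$$
The matrix $\Psi(n)$ is the identity at $t=0$, and it does not change when $(1,\dots,1)$ is added to $n$.

The series $w_0(n),\dots,w_{k-1}(n)$ form a basis of $U(C(n-\eps_0-\dots-\eps_{k-1}),k)$. Let $G_k(n;t)$ be the leading principal $k\times k$ minor of $\Psi(n)$, and put $F_k(z):=\prod_{s=1}^kF(\ze^{2s-k-1}z)$. Multilinear expansion of the Wronskian and (\ref{EVand}) give
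\begin{equation}\label{ECong}
P_k(n)\equiv F_k(z)\,G_k(n;(-1)^{k-1}t)\pmod{z^{p\wid(n)+1}}.
\end{equation}

\begin{Lemma}\label{LDet}
Let $\bla$ have total size $d$. If $\wid(n)$ is large compared to $d$, then
$$
\frac{\tau(C(n;\bla))}{\tau(n)}=(-1)^{\sum_i(i+1)|\la^{(i)}|}\det\Big([t^{(\la^{(i)})'_s-s+r}]\Psi_{ji}(n)\Big)_{(j,r),(i,s)},
$$
where $0\leq i,j<p$ and $1\leq r,s\leq d$.
\end{Lemma}
\begin{proof}
Let $N=C(n)-pd$. The series $t^{1-r}w_j(n)$ lie in $U(N,pd)$. The set $C(n;\bla)$ is obtained from $N$ by removing the $pd$ elements $a_i+p((\la^{(i)})'_s-s)$, and the displayed matrix lists the coefficients of our series at these elements. For the empty quotient this matrix is unitriangular, so the series form a basis.

Apply Lemma~\ref{LJacobi} to $\bla$ and to the empty quotient. As the width is large, the relative order of the removed elements is the same in both cases. Moreover, if $b\in N$, $b\equiv a_i\pmod p$ and $|b-a_i|\leq pd$, then $N$ has exactly $i+1$ elements in $[b,b+p)$. This gives the sign.
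\end{proof}

\begin{Lemma}\label{LRec}
Let $i\neq j$ and $g_{ji}(n):=[t]\Psi_{jj}(n+\eps_i)-[t]\Psi_{jj}(n)$. Then:
\begin{enumerate}
\item[{\rm (i)}] $w_j(n+\eps_i)=w_j(n)+g_{ji}(n)\,w_j(n+\eps_j)$;
\item[{\rm (ii)}] $\Psi_{jj}(n+\eps_i)=\Psi_{jj}(n)+g_{ji}(n)\,t\,\Psi_{jj}(n+\eps_j)$;
\item[{\rm (iii)}] $\tau(n+\eps_j)\,\Psi_{ji}(n)\,\tau(n+\eps_i)^{-1}=\pm g_{ji}(n)\,t\,\Psi_{ii}(n+\eps_i-\eps_j)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The difference $w_j(n+\eps_i)-w_j(n)$ lies in $U(C(n-\eps_j),2)$ and does not involve $z^{a_j-p}$. So it lies in $U(C(n),1)$, which is spanned by $w_j(n+\eps_j)$. Comparing the terms with exponents congruent to $a_j$, we get (i) and (ii).

By (\ref{ECramer}), the coefficient of $z^{a_i}$ is $\pm\tau(n+\eps_i-\eps_j)/\tau(n)$ in $w_j(n)$, and $\pm\tau(n+\eps_i)/\tau(n+\eps_j)$ in $w_j(n+\eps_j)$. It is zero in $w_j(n+\eps_i)$. So (i) gives
$$
[z^{a_i}]w_j(n)=\pm g_{ji}(n)\,\tau(n+\eps_i)/\tau(n+\eps_j).
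$$
Both $w_j(n)$ and $w_i(n+\eps_i-\eps_j)$ are multiples of $u_{C(n-\eps_j)}$, and $z^{a_i}$ has coefficient $1$ in the second of them. This proves (iii).
\end{proof}

\subsection{Blocks of weight one}
For $0\leq k\leq p$ put
$$
q_k(n):=(-1)^{k-1}\sum_{j<k}[t]\Psi_{jj}(n)=[z^p]P_k(n)-[z^p]F_k.
$$
The second equality comes from (\ref{ECong}).

\begin{Lemma}\label{LBound}
The functions $q_k$ are bounded on the set of vectors of large enough width.
\end{Lemma}
\begin{proof}
They are bounded below, since $P_k(n)$ has non-negative coefficients. Let $0<k<p$. Theorem~\ref{TRock} with $\mu=(1)$ and Lemma~\ref{LDet} give
\begin{align*}
0\leq\vp_F(\Theta_n\de_k(s_1))/\tau(n)
&=(-1)^k[t]\Psi_{k-1,k-1}(n)+(-1)^{k+1}[t]\Psi_{kk}(n)\\
&=-q_{k-1}(n)-2q_k(n)-q_{k+1}(n).
\end{align*}
So $q_k$ is bounded above. Finally, $q_0$ and $q_p$ are constant.
\end{proof}

We now let $n$ tend to infinity along the multiples of $\rho:=(0,1,\dots,p-1)$.

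\begin{Proposition}\label{PLimit}
There are $X_0,\dots,X_{p-1}\in1+t\R[[t]]$ such that suitable conjugates of the matrices $\Psi(M\rho)$ by real diagonal matrices tend to $\operatorname{diag}(X_0,\dots,X_{p-1})$ as $M\to\infty$.
\end{Proposition}
\begin{proof}
Let $K_R(M)$ be the set of all $n$ with $|n_j-Mj|\leq R$ for every $j$. Call a real function of $n$ {\em tame} if, for each $R$, its oscillations on the sets $K_R(M)$ have a finite sum over all large $M$. Since $(M+1)\rho\in K_p(M)$, a tame function has a limit along $M\rho$, and it tends to this limit uniformly on $K_R(M)$ for each $R$.

By (\ref{EMono2}) and Lemma~\ref{LBound}, the sequence $q_k(M\rho)$ is non-decreasing and bounded, and
$$
q_k((M-2R)\rho)\leq q_k(n)\leq q_k((M+2R)\rho)\qquad(n\in K_R(M)).
$$
So the $q_k$ are tame, and hence so are the functions $[t]\Psi_{jj}$. In particular, the maxima of $|g_{ji}|$ on the sets $K_R(M)$ have a finite sum over large $M$.

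We claim that $[t^r]\Psi_{jj}$ is tame for every $r$. Modulo $(1,\dots,1)$, any two points of $K_R(M)$ are joined by a bounded number of steps $\pm\eps_i$ with $i\neq j$. By Lemma~\ref{LRec}(ii), such a step changes $[t^r]\Psi_{jj}$ by a value of $\pm g_{ji}$ times a value of $[t^{r-1}]\Psi_{jj}$. Both values are taken in $K_{R'}(M)$, for some $R'$ depending only on $R$. The claim follows by induction on $r$.

Put $X_j:=\lim\Psi_{jj}(M\rho)$, and conjugate $\Psi(M\rho)$ by the diagonal matrix with entries $\tau(M\rho+\eps_j)$. By Lemma~\ref{LRec}(iii), the off-diagonal entries of the result tend to zero.
\end{proof}

\subsection{Blocks of arbitrary weight}
Put $X_{-1}:=1$ and
$$
Y_k(t):=X_{k-1}((-1)^kt)/X_k((-1)^kt)\qquad(0\leq k<p).
$$

\begin{Proposition}\label{PY}
The series $Y_1,\dots,Y_{p-1}$ are strongly positive. If $F$ is strongly positive, then so is $Y_0$.
\end{Proposition}
\begin{proof}
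Define homomorphisms $\xi_i:\La\to\R$ by $\sum_r\xi_i(e_r)t^r=X_i((-1)^{i+1}t)$. Then $\sum_r\xi_i(h_r)t^r=1/X_i((-1)^it)$. Put $\xi=\xi_0\otimes\dots\otimes\xi_{p-1}$.

The determinant in Lemma~\ref{LDet} does not change when $\Psi(n)$ is conjugated by a real diagonal matrix. So Proposition~\ref{PLimit} and the dual Jacobi-Trudi formula give
$$
\lim_{M\to\infty}\vp_F(\Theta_{M\rho}f)/\tau(M\rho)=\xi(f)\qquad(f\in\La^{\otimes p}).
$$
For $k>0$, the element $\de_k(h_r)$ is $\sum_ae_a\otimes h_{r-a}$, placed in the factors $k-1,k$. It follows that $\xi\circ\de_k=\vp_{Y_k}$, and this is also true for $k=0$. Now take $f=\de_k(y_\mu)$, and apply Theorem~\ref{TRock} and Lemma~\ref{LRock0}.
\end{proof}

\subsection{The limit functions}
Put $G_k:=X_0\cdots X_{k-1}$. By (\ref{ECong}), (\ref{EMono2}) and Proposition~\ref{PLimit}, the polynomials $P_k(M\rho)$ increase coefficientwise to
\begin{equation}\label{ED}
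D_k(z):=F_k(z)\,G_k((-1)^{k-1}t).
\end{equation}
In particular $D_k$ has non-negative coefficients, and $D_0=D_p=1$. Since $F_k(\ze z)F_k(\ze^{-1}z)=F_{k-1}(z)F_{k+1}(z)$, we have
\begin{equation}\label{ET}
D_k(\ze z)\,D_k(\ze^{-1}z)=Y_k(z^p)\,D_{k-1}(z)\,D_{k+1}(z)\qquad(0<k<p).
\end{equation}

\begin{Lemma}\label{LEntire}
Let $0<k<p$. Then $D_k$ and $Y_k$ are entire, $D_k$ has no zeros in $\Sigma$, and $|D_k(\ze^{-2}z)|\leq|D_k(z)|$ for $z\in\Sigma^+$.
\end{Lemma}
\begin{proof}
We have $P_1(n)=z^{p-a_0}Fw_0(n)$. Let $i>0$. By (\ref{EMono}), $g_{0i}(n)=q_1(n+\eps_i)-q_1(n)\geq0$ and $P_1(n+\eps_0)\ll P_1(n)$. So Lemma~\ref{LRec}(i) gives
$$
P_1(n+\eps_i)=P_1(n)+g_{0i}(n)\,t\,P_1(n+\eps_0)\ll e^{g_{0i}(n)t}P_1(n).
$$
We can pass from $M\rho$ to $(M+1)\rho$ by such steps. Hence, for a fixed large $M$, we get $D_1\ll e^{at}P_1(M\rho)$, where $a=\sup_{M'\geq M}q_1(M'\rho)-q_1(M\rho)<\infty$. So $D_1$ is entire.

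The three factors on the right of (\ref{ET}) have non-negative coefficients and constant term $1$, so each of them is dominated by the left hand side. By induction on $k$, all $D_k$ and $Y_k$ with $0<k<p$ are entire. It follows that $P_k(M\rho)\to D_k$ locally uniformly. By Hurwitz's theorem, $D_k$ has no zeros in the interior of $\Sigma$. It has none on the boundary, because the right hand side of (\ref{ET}) is positive for $z>0$.

Finally, let $P=P_k(M\rho)$. The rational function $P(\ze^{-2}z)/P(z)$ is bounded on $\Sigma^+$. Its modulus is $1$ on the ray $\ze\R_{>0}$, and at most $1$ on $\R_{>0}$, since $P$ has non-negative coefficients. Apply the maximum principle and let $M\to\infty$.
\end{proof}

For an entire function $E$ with $E(0)=1$, let $Z(E)$ be the multiset of the numbers $-1/w$, where $w$ runs over the zeros of $E$. If $E$ has non-negative coefficients, then $Z(E)$ avoids $\R_{\leq0}$.

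\begin{Theorem}\label{TStep}
The function $D:=D_1$ is entire, has non-negative coefficients, and satisfies:
\begin{enumerate}
\item[{\rm (i)}] $F(z)=D(z)\,Y_0(z^p)$;
\item[{\rm (ii)}] $Z(D)=\bigsqcup_{k=1}^{p-1}\si_{p-k}(Z(Y_k))$;
\item[{\rm (iii)}] $|D(\ze z)|\leq|D(\ze^{-1}z)|$ for $\im z\geq0$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(i) is the case $k=1$ of (\ref{ED}).

(ii) Put $H_k=G_k/X_0^k$. By (\ref{ED}) and the definition of $Y_k$,
\begin{equation}\label{EH}
D_k(z)=H_k((-1)^{k-1}t)\prod_{s=1}^kD(\ze^{2s-k-1}z),\qquad
Y_k((-1)^kt)=\frac{H_k(t)^2}{H_{k-1}(t)H_{k+1}(t)}.
\end{equation}
In particular the $H_k$ are meromorphic on $\C$. Fix $t_0\neq0$ and number its $p$th roots so that $|\arg z_1|\leq\dots\leq|\arg z_p|$. Let $o_r$ be the order of $D$ at $z_r$. As $z_1\in\Sigma$, we have $o_1=0$.

For $0<k<p$ we can write $\{z_1,\dots,z_k\}=\{\ze^{2s-k-1}z\mid1\leq s\leq k\}$ with $z\in\Sigma$, and then $D_k(z)\neq0$. So $H_k$ has order $-(o_1+\dots+o_k)$ at $t_0$. The same is true for $k=0$ and $k=p$, since $D_0=D_p=1$. Therefore $Y_k$ has order $o_{k+1}-o_k$ at $(-1)^kt_0$.

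This says that the zeros of $D$ over $t_0$ are obtained by taking, for each $k$, one copy of $\{z_{k+1},\dots,z_p\}$ for each zero of $Y_k$ at $(-1)^kt_0$. Such a zero contributes $\be=(-1)^{k+1}/t_0$ to $Z(Y_k)$. The numbers $-1/z_{k+1},\dots,-1/z_p$ are those $p-k$ of the $p$th roots of $(-1)^{p-k-1}\be$ which are nearest to the positive real axis. So they form $\si_{p-k}(\{\be\})$.

(iii) By (\ref{EH}), $D_k(\ze^{-2}z)D(\ze^{k-1}z)=D_k(z)D(\ze^{-k-1}z)$. So Lemma~\ref{LEntire} gives $|D(\ze^{-k-1}z)|\leq|D(\ze^{k-1}z)|$ on $\Sigma^+$ for $0<k<p$. Fix $r>0$ and put $f(\vt)=|D(re^{\pi\ii\vt/p})|$. This function is even and has period $2p$. We obtain
$$
f(k+\vt)\leq f(k-\vt)\qquad(0\leq k\leq p,\ 0\leq\vt\leq1),
$$
with equality for $k=0$ and $k=p$. Hence
$f(k+1+\vt)\leq f(k+1-\vt)\leq f(k-1+\vt)$ for $0\leq k<p$ and $0\leq\vt\leq1$. This is (iii) for $z=re^{\pi\ii(k+\vt)/p}$.
\end{proof}

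\section{Proof of the Main Theorem}

\subsection{The inductive step}

\begin{Proposition}\label{PInd}
If $E$ is entire and strongly positive, then $Z(E)$ is a disjoint union of multisets $\al S(x)$ with $\al>0$ and $x\in\hat I$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{LPos}, the series $F=Ee^z$ is strongly positive and satisfies the assumption of \S\ref{SZero}. By Proposition~\ref{PY}, all of $Y_0,\dots,Y_{p-1}$ are strongly positive. They are entire by Lemma~\ref{LEntire} and because $Y_0(z^p)\ll F$. Theorem~\ref{TStep}(i),(ii) gives
\begin{equation}\label{ERec}
Z(E)=\bigsqcup_{m=1}^p\si_m(Z(Y_{p-m})).
\end{equation}

Let $Z_r(E)$ be the part of $Z(E)$ on the circle of radius $r$. It is finite. We prove that it has the required form by induction on $|Z_r(E)|$, for all $E$ and $r$ at once. The empty case is clear. By (\ref{ERec}),
$$
|Z_r(E)|=\sum_{m=1}^pm\,|Z_{r^p}(Y_{p-m})|.
$$
If some term with $m>1$ is non-zero, then each $Z_{r^p}(Y_{p-m})$ is smaller than $Z_r(E)$, and we conclude by the induction hypothesis and (\ref{EDigit}).

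Otherwise $Z_r(E)=\si_1(Z_{r^p}(Y_{p-1}))$, and we repeat the argument with $Y_{p-1}$ in place of $E$. If the previous case occurs after finitely many repetitions, we again conclude by (\ref{EDigit}). If it never occurs, then every element of $Z_r(E)$ has argument less than $\pi/p^L$ in absolute value, for every $L$. Then $Z_r(E)$ is a union of copies of $\{r\}=rS(0)$.
\end{proof}

\subsection{Symmetric groups}
We use the canonical factorization of inner functions in the following form, see \cite[Chapter II, \S\S5--6]{Garnett}. Let $Q$ be meromorphic on $\C$, with $Q(0)=1$, $|Q|=1$ on $\R$, and $|Q|\leq1$ on the upper half-plane. Then the zeros $w$ of $Q$ satisfy $\sum|\im(1/w)|<\infty$, and $Q$ is the product of the corresponding Blaschke factors and a function $e^{\ii az}$ with $a\geq0$.

In view of Proposition~\ref{PExist} and Lemma~\ref{LBlaschke}, part (i) of the Main Theorem reduces to the following statement: every positive sequence $\bc$ with $c_1=1$ has the form (\ref{ESeq}) with $\ga\geq0$.

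Let $\epsilon>0$. By Lemma~\ref{LPos}, Theorem~\ref{TStep} applies to $F=F_\bc e^{\epsilon z}$. As $(\ze z)^p=(\ze^{-1}z)^p$, we get
$$
e^{2\ii\epsilon\sin(\pi/p)z}\,Q_\bc(z)=D(\ze z)/D(\ze^{-1}z).
$$
By Theorem~\ref{TStep}(iii), the factorization above applies to this function. By Theorem~\ref{TStep}(ii), Propositions~\ref{PY} and~\ref{PInd}, and (\ref{EDigit}), the multiset $Z(D)$ is a disjoint union of multisets $\al_jS(x_j)$. Here $x_j\in I$, since only the $\si_m$ with $m<p$ occur. So $D(\ze z)/D(\ze^{-1}z)$ has the same zeros as all the $B_{\al_j,x_j}$ together. These zeros do not depend on $\epsilon$, and so by Lemma~\ref{LBlaschke}(ii) neither do the pairs $(\al_j,x_j)$.

It follows that $\sum_j\al_jd_1(x_j)<\infty$ and
$$
Q_\bc(z)=e^{2\ii\ga\sin(\pi/p)z}\prod_jB_{\al_j,x_j}(z)
$$
for a real number $\ga$ with $\ga+\epsilon\geq0$. As $\epsilon$ is arbitrary, $\ga\geq0$. By Lemma~\ref{LBlaschke}(iii), $\bc$ is given by (\ref{ESeq}). This proves part (i).

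\begin{Corollary}\label{CFinite}
Let $V_n$ be non-zero finite-dimensional $\FF\SSS_n$-modules with Brauer characters $\psi_n$. Then every pointwise limit point of the sequence $\psi_n/\psi_n(1)$ is the barycenter of a probability measure on $\{\chi_\om\mid\om\in\Omega\}$. Conversely, each $\chi_\om$ is the limit of such a sequence with all $V_n$ irreducible.
\end{Corollary}
\begin{proof}
A limit point lies in $\B(\SSS_\infty)$, so the first claim follows from Choquet's theorem.

For the second, the restriction of $\chi_\om$ to $\SSS_n$ is the barycenter of a probability measure on the normalized irreducible Brauer characters. Extend these by zero, and regard the measures as living on the compact space of functions bounded by $1$. Any weak limit point is supported on $\B(\SSS_\infty)$ and has barycenter $\chi_\om$. As $\chi_\om$ is extreme, the measures converge to the point mass at $\chi_\om$.
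\end{proof}

\subsection{Alternating groups}
A Brauer character $\psi$ of $\AAA_\infty$ is invariant under conjugation by $\SSS_\infty$. So its extension by zero to $\SSS_\infty$ restricts to $\frac12\operatorname{Ind}_{\AAA_n}^{\SSS_n}(\psi|_{\AAA_n})$ on each $\SSS_n$, $n\geq2$, and is a Brauer character. Thus restriction maps $\B(\SSS_\infty)$ onto $\B(\AAA_\infty)$. It follows that every extreme point of $\B(\AAA_\infty)$ is the restriction of some $\chi_\om$. Conversely, all these restrictions are multiplicative, so they are extreme by the variance argument in Lemma~\ref{LRing}. This proves part (ii).

\subsection{Double covers}\label{SSSpin}
Let $p$ be odd. We use two facts due to Schur, see \cite[Chapters 3 and 6]{HH}. First, if $g\in\hat\SSS_\infty$ has image of even order, then $g$ is conjugate to its product with the central involution. So all spin Brauer characters vanish at $g$. Secondly, the normalized sums of the basic spin characters of the groups $\hat\SSS_n$ are compatible with restriction, and so define a function $\eta$ on $\hat\SSS_\infty$. If the image of $g$ has odd cycle lengths $k_1,k_2,\dots$, then $\eta(g)^2=\prod_s2^{1-k_s}$.

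We regard $\eta$ as a spin Brauer character. By these facts, $\psi\mapsto\eta\psi$ is an injective continuous affine map from the set of spin Brauer characters of $\hat\SSS_\infty$ into $\B(\SSS_\infty)$. Let $\mathcal E$ be its image.

For $x\in I$, let $x^*\in I$ be obtained by replacing the first digit $x^{(1)}$ by $p-2-x^{(1)}$. Then $d_k(x^*)=(-1)^{k-1}d_k(x)$. So $\sgn\cdot\chi_\om=\chi_{\om^*}$, where $\om^*=\{(\al_j,x_j^*)\}$. As $p$ is odd, exactly one of $x,x^*$ is less than $(p-1)/(2p)$. Let $\Omega_0$ be the set of $\om\in\Omega$ with all $x_j<(p-1)/(2p)$. Then
$$
\om\mapsto\om^+:=\{(\al_j/2,x_j)\}\sqcup\{(\al_j/2,x_j^*)\}
$$
is a bijection from $\Omega_0$ onto the set of elements of $\Omega$ fixed by $*$. Comparing values on cycles, we find $\eta^2\chi_\om=\chi_{\om^+}$. So $\chi_{\om^+}$ lies in $\mathcal E$, and it is an extreme point of $\mathcal E$ by part (i).

Conversely, write an element of $\mathcal E$ as the barycenter of a measure on the extreme points of $\B(\SSS_\infty)$. For even $k$ prime to $p$, the element vanishes on a product of two disjoint $k$-cycles. So the square of the value on a $k$-cycle has mean zero. Hence the measure is concentrated on the $\chi_\om$ with $\chi_\om=\sgn\cdot\chi_\om$, which by part (i) are the $\chi_{\om^+}$, $\om\in\Omega_0$. These are therefore the only extreme points of $\mathcal E$. This proves part (iii) for $\hat\SSS_\infty$.

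Finally, $\hat\AAA_n$ commutes with the lifts of the transposition $(n+1,n+2)$. So every Brauer character of $\hat\AAA_\infty$ is invariant under conjugation by $\hat\SSS_\infty$, and its extension by zero is a Brauer character, as above. Spin Brauer characters of $\hat\SSS_\infty$ vanish outside $\hat\AAA_\infty$. So restriction is an affine bijection between the spin Brauer characters of the two groups, and part (iii) follows for $\hat\AAA_\infty$ as well.

\small
\begin{thebibliography}{99}

\bibitem{ASW} M. Aissen, I.J. Schoenberg and A. Whitney, On the generating functions of totally positive sequences I, {\em J. Analyse Math.} {\bf 2} (1952), 93--103.

\bibitem{BK} A. Baranov and A. Kleshchev, Maximal ideals of modular group algebras of the finitary symmetric and alternating groups, {\em Trans. Amer. Math. Soc.} {\bf 351} (1999), 595--617.

\bibitem{BEO} D. Benson, P. Etingof and V. Ostrik, New incompressible symmetric tensor categories in positive characteristic, {\em Duke Math. J.} {\bf 172} (2023), 105--200.

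\bibitem{CT} J. Chuang and K.M. Tan, Filtrations in Rouquier blocks of symmetric groups and Schur algebras, {\em Proc. London Math. Soc.} {\bf 86} (2003), 685--706.

\bibitem{CEnv} K. Coulembier, Monoidal abelian envelopes, {\em Compos. Math.} {\bf 157} (2021), 1584--1609.

\bibitem{CInd} K. Coulembier, Inductive systems of the symmetric group, polynomial functors and tensor categories, arXiv:2406.00892.

\bibitem{CPrime} K. Coulembier, A special class of prime ideals for infinite symmetric group algebras, arXiv:2507.03309.

\bibitem{Donkin} S. Donkin, On tilting modules for algebraic groups, {\em Math. Z.} {\bf 212} (1993), 39--60.

\bibitem{Edrei} A. Edrei, On the generating functions of totally positive sequences II, {\em J. Analyse Math.} {\bf 2} (1952), 104--109.

\bibitem{EK} A. Evseev and A. Kleshchev, Blocks of symmetric groups, semicuspidal KLR algebras and zigzag Schur-Weyl duality, {\em Ann. of Math.} {\bf 188} (2018), 453--512.

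\bibitem{Garnett} J.B. Garnett, {\em Bounded Analytic Functions}, Academic Press, 1981.

\bibitem{Green} J.A. Green, {\em Polynomial Representations of $GL_n$}, Lecture Notes in Math. {\bf 830}, Springer, 1980.

\bibitem{HH} P.N. Hoffman and J.F. Humphreys, {\em Projective Representations of the Symmetric Groups}, Oxford University Press, 1992.

\bibitem{HKK} O. Holtz, S. Khrushchev and O. Kushel, Generalized Hurwitz matrices, generalized Euclidean algorithm, and forbidden sectors of the complex plane, {\em Comput. Methods Funct. Theory} {\bf 16} (2016), 395--431.

\bibitem{Jan} J.C. Jantzen, {\em Representations of Algebraic Groups}, 2nd edition, Amer. Math. Soc., 2003.

\bibitem{KM} A. Kleshchev and R. Muth, Schurifying quasi-hereditary algebras, {\em Proc. London Math. Soc.} {\bf 125} (2022), 626--680.

\bibitem{KT} A.S. Kleshchev and P.H. Tiep, Small-dimensional projective representations of symmetric and alternating groups, {\em Algebra Number Theory} {\bf 6} (2012), 1773--1816.

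\bibitem{LP} T. Lam and P. Pylyavskyy, Total positivity for loop groups II: Chevalley generators, {\em Transform. Groups} {\bf 18} (2013), 179--231.

\bibitem{LM} B. Leclerc and H. Miyachi, Some closed formulas for canonical bases of Fock spaces, {\em Represent. Theory} {\bf 6} (2002), 290--312.

\bibitem{Mac} I.G. Macdonald, {\em Symmetric Functions and Hall Polynomials}, 2nd edition, Oxford University Press, 1995.

\bibitem{Naz} M.L. Nazarov, Projective representations of the infinite symmetric group, {\em Adv. Soviet Math.} {\bf 9} (1992), 115--130.

\bibitem{Thoma} E. Thoma, Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe, {\em Math. Z.} {\bf 85} (1964), 40--61.

\bibitem{Turner} W. Turner, Rock blocks, {\em Mem. Amer. Math. Soc.} {\bf 202} (2009), no. 947.

\bibitem{VK} A.M. Vershik and S.V. Kerov, Asymptotic theory of characters of the symmetric group, {\em Funct. Anal. Appl.} {\bf 15} (1981), 246--255.

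\bibitem{VKRing} A.M. Vershik and S.V. Kerov, The $K$-functor (Grothendieck group) of the infinite symmetric group, {\em J. Soviet Math.} {\bf 28} (1985), 549--568.

\end{thebibliography}

\end{document}
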